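\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\e}{\epsilon}
\newcommand{\mc}{\mathcal}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[A square-root gap for hyperbolic quadratic maps]{A Square-Root Gap for Dynamical Zeta Functions of Hyperbolic Quadratic Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $z^2+c$ be hyperbolic, with $c\in\C\setminus[-2,1/4]$, and let $\delta$ be the dimension of its Julia set. We show that for every $\e>0$ its dynamical zeta function has only finitely many zeros with $\Re s>\delta/2+\e$. This is the exponent that Jakobson and Naud conjectured for hyperbolic surfaces. If the Julia set is not real, the result holds for all holonomy twists at once. The main step is a fractal uncertainty principle with the optimal exponent for nonlinear self-conformal sets in the line and in the plane.
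\end{abstract}

\maketitle

\section{Introduction}

Let $f(z)=z^2+c$ be hyperbolic, with Julia set $\mc J$ of Hausdorff dimension $\delta$. We assume throughout that $c\notin[-2,1/4]$. This allows every $c$ outside the Mandelbrot set and every non-real hyperbolic parameter inside it. Put $\K=\R$ if $c<-2$ and $\K=\C$ otherwise, so that $\mc J\subset\K$, and let $d=\dim_\R\K$.

For $s\in\C$ and $k\in\Z$, with $k=0$ if $\K=\R$, define
\[
W_{s,k}(\lambda)=|\lambda|^s(\lambda/|\lambda|)^k,\qquad
\mc L_{s,k}u(z)=\sum_{f(y)=z}W_{s,k}(f'(y))^{-1}u(y).
\]
Take a small neighborhood of $\mc J$ in the complexification $\C^d$ of $\K$ which the inverse branches of $f$ map compactly into itself. The operator $\mc L_{s,k}$ is of trace class on the Bergman space $\mc H$ of this neighborhood. The dynamical zeta function is the entire function $Z(s,k)=\det(I-\mc L_{s,k})$. For $\Re s>\delta$ it is given by \cite{Rue,JP}
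\begin{equation}\label{trace}
Z(s,k)=\exp\Big(-\sum_{n\ge1}\frac1n\sum_{z\in\mc J,\ f^nz=z}
\frac{W_{s,k}((f^n)'(z))^{-1}}{|1-(f^n)'(z)^{-1}|^d}\Big).
\end{equation}
For $c<-2$, $Z(s,0)$ is the function $Z(s)$ studied in \cite{Fu}. Our main result is as follows.

\begin{theorem}\label{main}
For every $\e>0$ there is $T_0$ such that $1$ is not an eigenvalue of $\mc L_{s,k}$ when $\Re s>\delta/2+\e$ and $|\Im s|+|k|>T_0$.
\end{theorem}

\begin{corollary}\label{zeros}
For every $\e>0$, only finitely many pairs $(s,k)$ satisfy $Z(s,k)=0$ and $\Re s>\delta/2+\e$.
\end{corollary}

This gives a square-root error term in the smoothed prime orbit theorem. Let $\lambda_O$ be the multiplier of a primitive periodic orbit $O\subset\mc J$. For $\varphi\in C_c^\infty(\K\setminus\{0\})$, even if $\K=\R$, normalize the Mellin transform by $\varphi=\sum_k\frac1{2\pi i}\int\hat\varphi(s,k)W_{s,k}^{-1}\,ds$.

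\begin{corollary}\label{orbits}
For every $\e>0$, as $T\to\infty$,
\[
\sum_O\log|\lambda_O|\,\varphi(\lambda_O/T)
=\sum_{Z(s,k)=0,\ \Re s>\delta/2+\e}\hat\varphi(s,k)T^s+O(T^{\delta/2+\e}),
\]
where the finitely many zeros are counted with multiplicity.
\end{corollary}

Naud \cite{Naud}, for $c<-2$, and Oh and Winter \cite{OW}, for hyperbolic rational maps and their twists, obtained the half plane $\Re s>\delta-\e_0$ for some $\e_0>0$. Fu \cite{Fu} obtained $\Re s>1/2+\e$ for $c<-3.75$ and conjectured this for a much larger range of $c<-2$. Since $\delta<1$ when $c<-2$, Corollary \ref{zeros} proves that conjecture for all $c<-2$, with $1/2$ replaced by the smaller number $\delta/2$. The exponent $\delta/2$ was conjectured for Selberg zeta functions of convex co-compact surfaces by Jakobson and Naud \cite{JN}. In that setting, \cite{DZa,BD17,BD18} and most recently \cite{CD} improve on $\min(\delta,1/2)$ by much smaller amounts.

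We do not prove that infinitely many zeros approach the line $\Re s=\delta/2$, and our $T_0$ is ineffective. Real parameters in $[-2,1/4]$ are left out because they violate condition (N) below. For $c=0$ the conclusion is false.

The theorem follows from an optimal fractal uncertainty principle, Theorem \ref{fup}, by the strategy of \cite{DZa,DZw}. To prove the uncertainty principle we factor a Fourier matrix as in the fast Fourier transform, following Dyatlov and Jin \cite{DJ}. We prove a sharp fourth moment bound which remains true when the small factors are replaced by arbitrary matrices. This freedom allows us to pass from the Schatten exponent $p$ to $2p$, and so to reach the operator norm. The fourth moment bound is easy on average over a dilation. We remove the average by showing that the nonlinear dynamics itself randomizes the dilation. Here we use Furstenberg's method of turning extremal configurations into a stationary process \cite{Fur}, and an argument close to Tao's entropy decrement \cite{Tao}.

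Section \ref{secdyn} states the uncertainty principle and verifies its hypotheses for $f$. Section \ref{seceq} proves the equidistribution of derivatives. The factorization is set up in Section \ref{secref}, and the fourth moment bound is proved in Section \ref{secfour}. Sections \ref{secfup} and \ref{secmain} finish the proofs.

\medbreak\noindent{\bf Notation.}
We write $A\lesssim B$ for $A\le CB$, and $A\sim B$ if also $B\lesssim A$. Constants may depend on the dynamical system and on fixed parameters such as $\e$. The reversal of a word $w$ is $\bar w$. The Schatten norms of a matrix are $\|K\|_p$, and $\|K\|=\|K\|_\infty$. Functions on an index set are identified with diagonal matrices. A \emph{hyperplane} in $\K$ is a point if $\K=\R$ and a real affine line if $\K=\C$. Shannon entropy is denoted by $H$.

\section{Properties of the Dynamical System}\label{secdyn}

\subsection{Nonlinear systems}
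Let $D\subset\C$ be a disc. Let $g_a$, for $a$ in a finite alphabet, be holomorphic near $\overline D$, with $g_a(\overline D)\subset D$ and $g_a'\ne0$. If $\K=\R$, we require $D$ and the $g_a$ to be symmetric about $\R$. For a word $w=a_1\cdots a_n$ put
\[
g_w=g_{a_1}\circ\cdots\circ g_{a_n},\qquad \|w\|=\sup_D|g_w'|.
\]
We call $\|w\|$ the size of $w$. Contraction of the hyperbolic metric gives, for some $\theta<1$, the usual estimates
\[
\|w\|\lesssim\theta^{n},\qquad |g_w'|\sim\|w\|,\qquad \|uv\|\sim\|u\|\|v\|.
\]
They also hold on a slightly larger disc. Let $\Lambda\subset\K$ be the limit set and fix $o\in\Lambda$. Let $\delta$ be the exponent of convergence of $\sum_w\|w\|^s$. There are $O(\rho^{-\delta-\e})$ words of size at least $\rho$.

Let $\ell_a$ be a branch of $\log g_a'$ if $\K=\C$, and the continuation of $\log|g_a'|$ if $\K=\R$. Extend this to words by $\ell_{uv}=\ell_u\circ g_v+\ell_v$, and put
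\[
\xi_w=\ell_w'=g_w''/g_w',\qquad \psi_w=(g_w-g_w(o))/g_w'(o).
\]
Then $\xi_{uv}=\xi_v+g_v'\cdot\xi_u\circ g_v$ and $\xi_w=\psi_w''/\psi_w'$. Hence
\begin{equation}\label{holder}
\xi_{uv}=\xi_v+O(\|v\|),\qquad \psi_{uv}=\psi_v+O(\|v\|),
\end{equation}
with all derivatives. A \emph{history} $\omega$ is a finite or left-infinite word. Histories form a compact space, and by \eqref{holder} the functions $\xi_\omega,\psi_\omega$ are defined and continuous on it. The $\psi_\omega$ are uniformly bi-Lipschitz on discs of some fixed radius.

\begin{definition}
The system is \emph{nonlinear} if the following hold.
\begin{itemize}
\item[(S)] $|g_u(o)-g_v(o)|\gtrsim\|u\|$ for distinct words $u,v$ of equal length.
\item[(N)] For distinct infinite histories $\omega,\omega'$ we have $\psi_\omega\neq\psi_{\omega'}$. If $\K=\C$, moreover, no arc is mapped into a straight line by each of $\psi_\omega$ and $\psi_{\omega'}$.
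\end{itemize}
\end{definition}

The \emph{model sets} of the first kind are the sets $\psi_\omega(\Lambda)$, for all histories $\omega$. Those of the second kind are the sets $\{\xi_\omega(x):\omega\text{ infinite}\}$, for $x\in\Lambda$. For finite families $A,B$ of points of $\K$, let
\[
\mc F_\lambda(A,B)=\big(e^{i\Re(\lambda xy)}\big)_{y\in B,\,x\in A}.
\]

\begin{theorem}\label{fup}
Consider a nonlinear system, and let $\e>0$. If $\lambda\in\K$, $|\lambda|\geq1$, and $A,B$ are $|\lambda|^{-1}$-separated subsets of two model sets, then
\[
\|\mc F_\lambda(A,B)\|\lesssim|\lambda|^{\delta/2+\e},
\]
uniformly in the model sets.
\end{theorem}

\begin{remark}
Take empty histories and cover the $h$-neighborhood of $\Lambda$ by balls of radius $2h$. It follows that the unitary semiclassical Fourier transform on $\R^d$, cut off to this neighborhood on both sides, has norm $O(h^{(d-\delta)/2-\e})$. Testing on one ball shows that this exponent is optimal. According to \cite{HS}, no deterministic Cantor set in $\R$ was known to attain it.
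\end{remark}

We treat the two kinds together. For a history $\omega$ and a word $v$, put
\begin{align*}
q_v(\omega)&=\psi_\omega(g_vo), & r_v(\omega)&=(\psi_\omega\circ g_v)'(o) &&\text{(first kind)},\\
q_v(\omega)&=\xi_{\bar v}(x_\omega), & r_v(\omega)&=g_{\bar v}'(x_\omega) &&\text{(second kind)}.
\end{align*}
Here $x_\omega=g_{\bar\omega}(o)\in\Lambda$, understood as a limit if $\omega$ is infinite. In both cases $q_v$ is bounded and
\begin{equation}\label{cocycle}
q_{uv}(\omega)=q_u(\omega)+r_u(\omega)q_v(\omega u),\qquad r_{uv}(\omega)=r_u(\omega)r_v(\omega u).
\end{equation}
Changing $\omega$ while keeping its last $j$ letters changes $q_v$ by $O(\theta^j)$, and $r_v$ by a factor $1+O(\theta^j)$. The model sets are the sets $X_\omega$ of limits $\lim_nq_{a_1\cdots a_n}(\omega)$.

\subsection{Separation of the phase functions}
The derivatives $\xi_w$ of the phases are separated pointwise in \cite{Fu}, which is where $c<-3.75$ is needed. In general they can coincide, but only with small multiplicity. The proof is an entropy version of Kaufman's count of exceptional directions \cite{Kau}.

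\begin{lemma}\label{count}
Consider a nonlinear system. Let $\e>0$, $x\in\Lambda$, and let $B$ be a ball of radius $O(\rho)$, $\rho<1$. There are $O(\rho^{-\e})$ words with $\|w\|\ge\rho$ and $g_w(o)\in B$. The same holds with $\xi_w(x)$ or $\psi_\omega(g_wo)$ in place of $g_w(o)$.
\end{lemma}

\begin{proof}
These words have length $O(1+\log(1/\rho))$, so the statements on $g_w(o)$ and $\psi_\omega(g_wo)$ follow from (S). For $\xi_w$ consider the maps
\[
T_a(x,\eta)=\big(g_ax,\ (\eta-\xi_a(x))/g_a'(x)\big).
\]
Suppose $\eta,\xi_w(x)\in B$ and $\|w\|\ge\rho$. Apply the letters of $w$ to $(x,\eta)$ from right to left. The orbit stays in a fixed compact set $S\subset\Lambda\times\K$. It therefore suffices to show that the number of words of length $n$ whose orbit from a given point stays in $S$ is $e^{o(n)}$, uniformly in the point.

Suppose not. Choose uniformly among exponentially many such orbits, average over time, and take a weak limit. This gives a stationary process with $(x_i,\eta_i)=T_{a_i}(x_{i-1},\eta_{i-1})\in S$. Necessarily
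\[
x_0=\lim_n g_{a_0\cdots a_{-n}}(o),\qquad \eta_0=\xi_\omega(x_0),\quad \omega=\cdots a_2a_1 .
\]
Conditional entropy of a letter is concave and upper semicontinuous in the law, so $\kappa:=H(a_1\mid a_{\le0},\eta_0)>0$. The ergodic component is a function of $a_{\le0}$, so we may assume that the process is ergodic. Let $\mathfrak h$ be its entropy.

Let $\omega'=\cdots a_2'a_1'$ be a conditionally independent copy of $\omega$ given $(a_{\le0},\eta_0)$. Put $u_n=a_0\cdots a_{1-n}$, $w_n=a_n\cdots a_1$ and $w_n'=a_n'\cdots a_1'$. Given $a_{\le i}$, each of $\eta_0,\eta_i$ determines the other. The chain rule therefore gives $H(w_n'\mid (a_i)_{i\in\Z})=n\kappa$. Thus $H(u_n,w_n,w_n')\ge2n\mathfrak h+n\kappa$, while $H(w_n,w_n')\le2n\mathfrak h+o(n)$. So
\begin{equation}\label{excess}
H(u_n\mid w_n,w_n')\ge n\kappa-o(n).
\end{equation}

By the ergodic theorem, the conditional probability of $w_n$ given $(a_{\le0},\eta_0)$ is $e^{-n\kappa+o(n)}$. Hence $\omega\ne\omega'$ almost surely. By (N), $\Phi=\xi_\omega-\xi_{\omega'}$ is not identically zero, and it vanishes at $x_0$. So $\Phi^{(j)}(x_0)=0\neq\Phi^{(j+1)}(x_0)$ for some $j\geq0$.

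Let $\chi$ be the Lyapunov exponent and fix $\e'>0$. For a suitable $j_0$ and all large $n$, the following hold with probability at least $1-\e'$: we have $j\le j_0$ and $|\Phi^{(j+1)}(x_0)|\ge1/j_0$, and the sizes of $u_n,w_n,w_n'$ lie between $e^{-(\chi+\e')n}$ and $e^{-(\chi-\e')n}$. By \eqref{holder}, the function $\Phi_n=\xi_{w_n}-\xi_{w_n'}$ then satisfies
\[
|\Phi_n^{(j)}(x_0)|\lesssim e^{-(\chi-\e')n},\qquad|\Phi_n^{(j+1)}(x_0)|\gtrsim1 .
\]
This places $x_0$ in one of $O(1)$ balls of radius $O(e^{-(\chi-\e')n})$ determined by $w_n,w_n'$. By (S), only $O(e^{4\e'n})$ possibilities remain for $u_n$. So $H(u_n\mid w_n,w_n')\le C\e'n+O_{\e'}(1)$, contradicting \eqref{excess}.
\end{proof}

We will use the second part of (N) in a quantitative form.

\begin{lemma}\label{lines}
Consider a nonlinear system with $\K=\C$. There is $\alpha>0$ such that the following holds for all infinite histories $\omega,\omega'$ with different last letters, all lines $L,L'$ and all $\e\in(0,1)$. The set of $x\in\Lambda$ with $\psi_\omega(x)$ within $\e$ of $L$ and $\psi_{\omega'}(x)$ within $\e$ of $L'$ is covered by $O(1)$ discs of radius $\e^\alpha$, uniformly in all these data.
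\end{lemma}

\begin{proof}
Work in one of finitely many small discs covering $\Lambda$. There the set lies within $O(\e)$ of an arc $t\mapsto\psi_\omega^{-1}(a+bt)$, $|t|\le t_0$, where $L=a+b\R$ and $|b|=1$. Consider the signed distance from $\psi_{\omega'}\psi_\omega^{-1}(a+bt)$ to $L'$. These functions of $t$ form a compact family of analytic functions, and by (N) none is identically zero. Their orders of vanishing are therefore bounded. So their sublevel sets at height $O(\e)$ are covered by $O(1)$ intervals of length $\e^\alpha$.
\end{proof}

\subsection{Quadratic maps}

\begin{proposition}\label{quad}
Let $f$ be as in the introduction. There are a nonlinear system $g_\pm$, with the same $\K$ and $\delta$, and a locally univalent map $\pi$ defined near $\overline D$, such that $\pi\circ g_\pm=\pm\sqrt{\pi-c}$ and $\pi(\Lambda)=\mc J$.
\end{proposition}

\begin{proof}
Let $\mc P$ be the closure in $\C$ of $\{f^n(0):n\ge1\}$. If $|c|>2$, take $\pi=\mathrm{id}$ and $D=D(0,R)$ with $R$ slightly less than $|c|$.

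Otherwise, take a neighborhood $E$ of $\mc P\cup\{\infty\}$ in the sphere which misses $\mc J$, is a finite union of disjoint closed discs, and satisfies $f(E)\subset\operatorname{int}E$. Let $U$ be its complement, and let $\pi$ be the universal covering of $U$ by the unit disc. Let $g_\pm$ be lifts of $\pm\sqrt{\pi-c}$. Since $f^{-1}(U)\Subset U$, they contract the hyperbolic metric uniformly. We take for $D$ a large hyperbolic disc.

In both cases the points $\pi g_w(o)$, for $w$ of length $n$, are the $2^n$ points of $f^{-n}(\pi o)$. This gives $\pi(\Lambda)=\mc J$, and Bowen's formula identifies the two values of $\delta$. The inverse branches of $f^n$ on a fixed disc around $\pi o$ have disjoint images, so (S) follows from Koebe's theorem. It remains to prove (N).

\emph{Poincar\'e functions.} For infinite $\omega$ there is an entire function $P_\omega$ with $P_\omega\circ\psi_\omega=\pi$. Indeed, write $\omega=\omega_1v$ with $v$ of large length $n$. The function $f^n\circ\pi\circ\psi_{\omega_1}^{-1}(q_v(\omega_1)+r_v(\omega_1)t)$ has this property, and it is defined on a disc of radius $\sim\|v\|^{-1}$. These functions uniformize the leaves of \cite{LM}. Each is a covering over $\C\setminus\mc P$, because on a disc missing $\mc P$ the inverse branches of $f^n$ exist and shrink towards $\mc J$.

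Call the $P_\omega$, precomposed with invertible affine maps, Poincar\'e functions. Every Poincar\'e function $P$ factors as $P=f\circ P_2$, $P_2=f\circ P_3,\dots$, with all $P_j$ Poincar\'e functions.

A hyperbolic quadratic polynomial has no strictly preperiodic critical point. So $f$ is injective on $\mc P$, that is,
\begin{equation}\label{PP}
\mc P\cap(-\mc P)\subset\{0\}.
\end{equation}
If $b\neq c$, one of $\pm\sqrt{b-c}$ thus lies outside $\mc P$ and has a simple preimage under $P_2$. Since $P=P_2^2+c$, we conclude:
\begin{equation}\label{ram}
c\text{ is the only value without a simple preimage under }P.
\end{equation}

Let $\omega\ne\omega'$ be infinite, and let $v$ be their longest common suffix. By \eqref{cocycle} there are Poincar\'e functions $P,\tilde P$ with
\[
P\circ\psi_\omega=-\tilde P\circ\psi_{\omega'}=\pm\sqrt{\pi g_v-c}.
\]
If $\psi_\omega=\psi_{\omega'}$, then $\tilde P=-P$. This contradicts \eqref{ram}, as $c\ne0$.

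\emph{No arc is straightened twice.} Let $\K=\C$, and suppose that both $\psi_\omega$ and $\psi_{\omega'}$ straighten an arc. After affine changes of variable we get an analytic arc $\Gamma$, disjoint from $\pm\mc P$, with $\Gamma\subset P(\R)$ and $-\Gamma\subset\tilde P(\R)$. Write $F^*(t)=\overline{F(\bar t)}$. The Schwarz function $S$ of $\Gamma$, the holomorphic germ equal to $\bar z$ on $\Gamma$, is
\[
S(z)=P^*(P^{-1}(z))=-\tilde P^*(\tilde P^{-1}(-z)).
\]
Both formulas persist along paths which avoid the countable set $\mc P\cup(-\mc P)$. Near any $z\neq0$, by \eqref{PP}, one of them extends every branch of $S$ across $z$. Hence $S$ continues along every path in $\C\setminus\{0\}$. Continuing along the image of a path which ends at a simple zero of $P$, we reach a branch that is holomorphic at $0$. The fundamental group of $\C\setminus\{0\}$ is generated by a small loop, so $S$ is entire. Since $S^*\circ S=\mathrm{id}$, it is injective and thus affine. So $\Gamma$ lies in a line $L$; compare \cite{Dav}.

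Now $P(\R)\subset L$, and $P(\bar t)$ is the reflection of $P(t)$ in $L$. By \eqref{ram} this reflection fixes $c$, so $c\in L$. Then $P_2(\R)$ lies in a line through $0$. By the same argument this line contains $c$. Inductively $P_j(\R)\subset c\R$ for all $j\ge2$. Thus $f$ maps a segment of $c\R$ into $c\R$, which forces $c\in\R$ and hence $c>1/4$. For a real $t$ with $P(t)\in\Gamma$, the real backward orbit $P_j(t)$ accumulates on $\mc J$. But for $c>1/4$ every real point escapes to infinity. This is a contradiction.
\end{proof}

From now on we fix a nonlinear system.

\section{Equidistribution of Derivatives}\label{seceq}

\begin{proposition}\label{equi}
For every $\kappa>0$ there is $n_0$ such that for every $n_1$ there is $N$ with the following property. Let $z_1,\dots,z_N$ be independent random words with $\|z_i\|\sim\rho$, each taking any given value with probability at most $\rho^\kappa$. Let $w$ be a word and $x\in\Lambda$. Let $B\subset\K$ be a set whose $\rho^{n_1}$-neighborhood has measure at most $\rho^{n_0}$. Then
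\[
\PP\big(\ell_{wz_1\cdots z_N}(x)\in B\big)\le\rho,
\]
provided that $\rho$ is small in terms of $\kappa$, $n_1$ and the constants in $\|z_i\|\sim\rho$.
\end{proposition}

We use the following consequence of Bourgain's sum-product theorem, in the manner of \cite{BD17}. It is \cite[Proposition 3.2]{BD17} for $\K=\R$, after splitting by signs, and \cite[Proposition 3.1]{LNP} for $\K=\C$.

\begin{theorem}\label{sumprod}
For $\kappa>0$ there are $k\geq1$ and $\e_0>0$ such that the following holds. Let $\eta\in\K$, $|\eta|>1$, and let $\zeta_1,\dots,\zeta_k\in\K$ be independent, with $C^{-1}\le|\zeta_i|\le C$. Suppose that for all $\e\in[|\eta|^{-1},|\eta|^{-\e_0}]$, each $\zeta_i$ lies within $\e$ of any given hyperplane with probability at most $C\e^\kappa$. Then $|\E e^{i\Re(\eta\zeta_1\cdots\zeta_k)}|\lesssim_{C,\kappa}|\eta|^{-\e_0}$.
\end{theorem}

\begin{proof}[Proof of Proposition \ref{equi}]
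A \emph{$j$-block} is the concatenation of $j$ consecutive $z_i$. All values of $j$ below are bounded independently of $\rho$. All estimates are uniform in $w$ and $x$, so unused blocks can be fixed and absorbed in $w$.

A $j$-block $u$ has size $\sim\rho^j$. It takes any value with probability $O(\rho^{\kappa j})$, because each of its cut points is determined up to $O(1)$ choices. By Lemma \ref{count} and \eqref{holder},
\begin{equation}\label{ball}
\PP(Y\in B')\lesssim\rho^{\kappa j/2}\quad\text{for }Y=g_u(x),\ \psi_\omega(g_ux),\ \xi_{wu}(x)
\end{equation}
and every ball $B'$ of radius $O(\rho^j)$.

For consecutive blocks $u,z,v$ and independent copies $u',v'$ of $u,v$, put
\[
\Delta=(\ell_{wuzv}-\ell_{wu'zv}-\ell_{wuzv'}+\ell_{wu'zv'})(x),\qquad
\Xi=(\xi_{wu}-\xi_{wu'})(g_zo).
\]
Since $\Delta$ is the integral of $\xi_{wu}-\xi_{wu'}$ from $g_{zv'}x$ to $g_{zv}x$,
\begin{equation}\label{Delta}
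\Delta=g_z'(o)\,\Xi\,\big(\psi_z(g_vx)-\psi_z(g_{v'}x)\big)+O(\|z\|^2).
\end{equation}

\emph{Step 1: non-concentration of one coordinate.} Let $\phi$ be the identity if $\K=\R$, and $\phi=\Im$ if $\K=\C$. We claim that there are $A$ and $\kappa_1>0$, independent of $n$, such that for an $n$-block $y$ and an interval $J$,
\begin{equation}\label{step1}
\PP\big(\phi(\ell_{wy}(x))\in J\big)\lesssim|J|^{\kappa_1}\quad\text{if }\rho^n\le|J|\le\rho^{2A}.
\end{equation}
Take an integer $A\ge3$, with $\alpha(A-1)\ge2$ if $\K=\C$. Let $j$ be maximal with $|J|\le\rho^{2Aj}$. Let $y$ end in $uzv$, where $u,v$ are $j$-blocks and $z$ is an $Aj$-block. By two applications of Cauchy--Schwarz, it suffices to show
\[
\PP(|\phi(\Delta)|\le2\rho^{2Aj})\lesssim\rho^{\kappa j/4}.
\]
By \eqref{ball} we may assume $|\Xi|\ge\rho^j$. Then \eqref{Delta} puts $\psi_z(g_vx)$ within $O(\rho^{(A-1)j})$ of a hyperplane $L_z$. This hyperplane depends on $z,u,u',v'$ but not on $v$. If $\K=\R$, we are done by \eqref{ball}.

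If $\K=\C$, fix $u,u',v'$. The square of the probability of this last event is at most the probability that it holds, with the same $v$, for both $z$ and an independent copy $z'$. Let $b$ be the longest common suffix of $z$ and $z'$. If $\|b\|\le\rho^j$, then $z$ determines the last $j$-block of $z'$ up to $O(1)$ choices. This has probability $O(\rho^{\kappa j})$. Otherwise write $z=z^\circ b$ and $z'=z'^\circ b$. The words $z^\circ,z'^\circ$ have different last letters and sizes $O(\rho^{(A-1)j})$. Each of $\psi_{z^\circ},\psi_{z'^\circ}$ maps $g_{bv}x$ to within $O(\rho^{(A-1)j})$ of a line which does not depend on $v$. By \eqref{holder} and Lemma \ref{lines}, $g_{bv}x$ lies in one of $O(1)$ discs of radius $\rho^{2j}\le\|b\|\rho^j$. By Lemma \ref{count} this has probability $O(\rho^{\kappa j/2})$. This proves \eqref{step1}.

\emph{Step 2: non-concentration near hyperplanes.} For a $3n$-block $y$ put $\zeta=g_{wy}'(x)/(\|w\|\rho^{3n})$, so that $|\zeta|\sim1$. We claim that for every hyperplane $L$,
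\begin{equation}\label{step2}
\PP(\operatorname{dist}(\zeta,L)\le\e)\lesssim\e^{\kappa_1/5}\quad\text{if }\rho^n\le\e\le\rho^{4A}.
\end{equation}
For $\K=\R$ this follows from \eqref{step1}. For $\K=\C$, fix the middle $n$-block of $y$. Then $\zeta=\zeta_1\zeta_2+O(\rho^n)$, where $\zeta_1,\zeta_2$ are independent normalized derivatives. Their arguments obey \eqref{step1} and range over intervals of length $O(\log(1/\rho))$. Let $\zeta_1'$ be an independent copy of $\zeta_1$. The square of the probability in \eqref{step2} is at most the probability that $\zeta_2$ is within $O(\e)$ of both $L/\zeta_1$ and $L/\zeta_1'$. Either these lines make an angle less than $\sqrt\e$, or they confine $\zeta_2$ to a disc of radius $O(\sqrt\e)$. Both events have probability $O(\e^{\kappa_1/2}\log(1/\rho))$. This proves \eqref{step2}.

\emph{Step 3: Fourier decay.} Take $k,\e_0$ from Theorem \ref{sumprod} for $\kappa_1/5$. Fix $n$ with $(n-5)\e_0\ge4A$, and put $n_2=5nk+3n$. We claim that there is $\e_1>0$ such that, for an $n_1$-block $y$ and $\tau\in\K$,
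\begin{equation}\label{step3}
|\E e^{i\Re(\tau\ell_{wy}(x))}|\lesssim\rho^{\e_1}\quad\text{if }\rho^{-n_2}\le|\tau|\le\rho^{-n_1}.
\end{equation}
Let $y$ end in $uzv$, where $u,v$ are $1$-blocks and $z$ is a $j$-block with $\rho^{2-n}\le|\tau|\rho^j\le\rho^{1-n}$. By two applications of Cauchy--Schwarz, it suffices to bound $\E e^{i\Re(\tau\Delta)}$. Write $z=b_0y_1b_1\cdots y_kb_k$. Here the $y_i$ are $3n$-blocks, $b_1,\dots,b_k$ are $2n$-blocks, and $b_0$ consists of at least $2n$ blocks. Fix $u,u',v,v'$ and the $b_i$. The chain rule and \eqref{Delta} give
\[
\tau\Delta=\eta\zeta_1\cdots\zeta_k+O(\rho^n),\qquad
\zeta_i=g'_{b_{i-1}y_i}(g_{b_i}o)/(\|b_{i-1}\|\rho^{3n}),
\]
where $\eta$ does not depend on the $y_i$ and
\[
|\eta|\sim|\tau|\rho^j\,|(\xi_{wu}-\xi_{wu'})(g_{b_0}o)|\,|\psi_{b_k}(g_vx)-\psi_{b_k}(g_{v'}x)|.
\]
By \eqref{ball}, we have $\rho^{4-n}\lesssim|\eta|\lesssim\rho^{1-n}$ outside an event of probability $O(\rho^{\kappa/2})$. Now \eqref{step2} and Theorem \ref{sumprod} give \eqref{step3}.

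\emph{Step 4: conclusion.} Take an integer $t\ge2n_1/\e_1$ and $N=4n_1t$. Write $z_1\cdots z_N=y_1b_1\cdots y_tb_t$, with $n_1$-blocks $y_i$ and $3n_1$-blocks $b_i$, and put $b_0=w$. For fixed $b_i$,
\[
\ell:=\ell_{wz_1\cdots z_N}(x)=\mathrm{const}+\sum_i\ell_{b_{i-1}y_i}(g_{b_i}o)+O(\rho^{3n_1}).
\]
The summands are independent. So $|\E e^{i\Re(\tau\ell)}|\lesssim\rho^{2n_1}$ in the range of \eqref{step3}. The probability that $\ell$ lies in a given ball of radius $\rho^{n_1}$ is therefore
\[
\lesssim\rho^{dn_1}\int_{|\tau|\le\rho^{-n_1}}|\E e^{i\Re(\tau\ell)}|\,d\tau\lesssim\rho^{dn_1-2n_2}.
\]
The set $B$ is covered by $O(\rho^{n_0-dn_1})$ such balls, so $n_0=2n_2+2$ works.
\end{proof}

\section{Refined Fourier Matrices}\label{secref}

\subsection{Norms}
For a matrix $K$ and $2\le p\le\infty$ put
\[
\|K\|_{[p]}=\max_{A,B}\frac{\|1_BK1_A\|_p}{\min(|A|,|B|)^{1/p}},
\]
where $A$ and $B$ run over nonempty sets of columns and rows. Thus $\|K\|_{[\infty]}=\|K\|$, and $\|K\|_{[2]}$ is the largest Euclidean norm of a row or a column.

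\begin{lemma}\label{stable}
\emph{(a)} If $\varphi,\chi$ are $\K$-valued and bounded by $C$, then multiplying the entries $K(b,a)$ by $e^{i\Re(\varphi(a)\chi(b))}$ increases $\|K\|_{[p]}$ by a factor at most $e^{2C^2}$.

\emph{(b)} Let $A,B,A_0,B_0$ be bounded families of points. Suppose there are maps $A\to A_0$ and $B\to B_0$ which are at most $L$-to-one and move points by $O(|\lambda|^{-1})$. Then $\|\mc F_\lambda(A,B)\|_{[p]}\lesssim L^2\|\mc F_\lambda(A_0,B_0)\|_{[p]}$.
\end{lemma}

\begin{proof}
Diagonal contractions do not increase the norm, so (a) follows by expanding the exponential. For (b), split $A$ and $B$ into $L$ parts on which the maps are injective. Then apply (a) to both terms of $\lambda xy-\lambda x_0y_0=\lambda(x-x_0)\cdot y+x_0\cdot\lambda(y-y_0)$.
\end{proof}

\begin{lemma}\label{split}
Let $2\leq p<\infty$, $\e>0$ and $N\geq2$. A matrix $K$ with at most $N$ rows and columns and $\|K\|_{[p]}\le1$ is a sum of $O(\log N)$ matrices $G$, each of which satisfies
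\[
\|G\|\le u,\qquad\|G\|_{[2]}\lesssim N^\e u^{1-p/2}
\]
for some power of two $u\in[1,2N]$.
\end{lemma}

\begin{proof}
Let $n$ be the smaller dimension of $K$. Write $K=\sum_uK_u$, where $K_u$ carries the singular values in $(u/2,u]$, or in $[0,1]$ if $u=1$. Then $\|K_u\|_2^2\le(u/2)^{2-p}n$. Let $U$ be the number of values of $u$. Call a row or column bad if its squared norm in some $K_u$ exceeds $UN^\e(u/2)^{2-p}$. At most $nN^{-\e}$ rows and $nN^{-\e}$ columns are bad.

The restrictions of the $K_u$ to good rows and good columns have the required form. What remains of $K$ consists of two submatrices, each with at most $N^{-\e}$ times as many entries as $K$. Repeat the construction on these. It stops after at most $2/\e+1$ generations.
\end{proof}

\subsection{Trees}
Fix a large $M$ and one of the two kinds. Let $C_0=4/\inf|r_a(\omega)|$, the infimum being over letters, histories and both kinds. Put $\mathbb A=\{\sigma\in\K:1\le|\sigma|\le C_0\}$. Cut $\mathbb A$ into closed cells by a fine grid, and mark a point in each cell.

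A \emph{state} is a pair $(\omega,\sigma)$ of a history and a \emph{scale} $\sigma\in\mathbb A$. A \emph{type} $\tau$ of this state consists of a cell containing $\sigma$, with marked point $\hat\sigma$, and the word $\hat\omega$ formed by the last $j_0$ letters of $\omega$ (all of them if there are fewer). Let $\mc C(\tau)$ be the set of words $a$ with
\[
M|\hat\sigma r_a(\hat\omega)|\le C_0/2
\]
no proper prefix of which has this property. For these words $M|\hat\sigma r_a(\hat\omega)|\geq2$. Every right-infinite word has exactly one prefix in $\mc C(\tau)$.

A \emph{tree} is a rooted tree in which every vertex carries a state and a type of that state, subject to the following rule. The children of a vertex with state $(\omega,\sigma)$ and type $\tau$ are indexed by $a\in\mc C(\tau)$, and have the states
\[
(\omega a,\ M\sigma r_a(\omega)).
\]
The corresponding edge has \emph{word} $a$, \emph{label} $(\tau,a)$, \emph{increment} $\sigma q_a(\omega)$ and \emph{rounded increment} $\hat\sigma q_a(\hat\omega)$.

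We take the grid so fine, and $j_0$ so large, that the new scale lies in $\mathbb A$ and the two increments differ by at most $1/M$. Then every state is the root of a tree. There are finitely many labels. All increments are bounded by a constant $C_1$ independent of $M$. By \eqref{cocycle}, a downward path from $(\omega,\sigma)$ with words $a_i$, increments $x_i$ and final scale $\sigma_n$ satisfies
\begin{equation}\label{path}
\sum_{i=1}^nM^{1-i}x_i=\sigma q_{a_1\cdots a_n}(\omega),\qquad\sigma_n=M^n\sigma r_{a_1\cdots a_n}(\omega).
\end{equation}

Let $\mc V$ be the closure of the set of trees with a marked vertex, in the topology of convergence on bounded neighborhoods of that vertex. It is compact. We call its elements vertices. A vertex thus remembers its whole tree, and it may have infinitely many ancestors.

\subsection{Circuits}
Let $\mc V,\mc V'$ be two such spaces, of the same or of different kinds. A \emph{gate} is a function $G(\alpha,\beta)$ of a label $\alpha$ for $\mc V$ and a label $\beta$ for $\mc V'$. It gives a matrix on $\mc C(\tau)\times\mc C(\tau')$ for each pair of types. We write $\|G\|$ and $\|G\|_{[2]}$ for the largest norms of these matrices.

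A gate is \emph{separated} if any two labels $\alpha$ of the same type with $G(\alpha,\cdot)\not\equiv0$ have rounded increments at least $(4C_1+3)/M$ apart, and the same holds for the labels $\beta$.

Fix gates $G_1,\dots,G_n$ and \emph{roots} $v_0\in\mc V$, $v_n'\in\mc V'$. An \emph{input} $a$ is a downward path $v_0,v_1,\dots,v_n$. An \emph{output} $b$ is a downward path $v_n',v'_{n-1},\dots,v_0'$; note the order. Let $\alpha_i,x_i$ be the label and increment of the edge $v_{i-1}v_i$. Let $\beta_i,y_i$ be those of the edge $v_i'v_{i-1}'$. The \emph{circuit} of length $n$ with these data is the matrix
\begin{equation}\label{circuit}
K(b,a)=e^{i\Re\Theta(a,b)}\prod_{i=1}^nG_i(\alpha_i,\beta_i),\qquad
\Theta(a,b)=\sum_{i<j}M^{1+j-i}x_iy_j .
\end{equation}
The transpose of a circuit is a circuit with $\mc V$ and $\mc V'$ exchanged.

Cut at an index $m$. Let $\hat a$ be the path $v_0,\dots,v_m$, and $\hat b$ the path $v_n',\dots,v_m'$. The terms of $\Theta$ with $i\le m<j$ depend only on $\hat a,\hat b$. Therefore
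\begin{equation}\label{fft}
K(b,a)=K^2_{\hat b}(b,\hat a)\,D(\hat b,\hat a)\,K^1_{\hat a}(\hat b,a),\qquad|D|=1,
\end{equation}
where $K^1_{\hat a}$ is the circuit with roots $v_m,v_n'$ and $K^2_{\hat b}$ is the circuit with roots $v_0,v_m'$. This is a product of two block diagonal matrices and a diagonal unitary. By induction,
\begin{equation}\label{opnorm}
\|K\|\le\prod_i\|G_i\|.
\end{equation}

\section{A Fourth Moment Bound}\label{secfour}

\begin{proposition}\label{four}
Let $\mc G$ be a finite set of separated gates with $\|G\|_{[2]}\le1$. Then $\|K\|_{[4]}\le e^{o(n)}$, uniformly over circuits $K$ of length $n$ with gates in $\mc G$.
\end{proposition}

In this section all gates lie in $\mc G$, and constants may depend on $M$, the types and $\mc G$. We work with the norm
\[
\mc N(K)=\sup_\varphi\frac{\|K\varphi\|_4}{\|\varphi\|_4},
\]
where $\varphi$ runs over diagonal matrices. Expanding the trace shows that $\mc N(K)^4$ is the operator norm of the matrix with entries $|K^*K(a,a')|^2$. Since $\|K\|_{[4]}\le\max(\mc N(K),\mc N(K^T))$, it suffices to bound $\mc N$.

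\subsection{The bound on average}

\begin{lemma}\label{mean}
Let $K$ be a circuit of length $m$. For $\varsigma\in\K$, let $K_\varsigma$ be obtained from it by replacing $\Theta$ with $\varsigma\Theta$. For every input $a$,
\[
\int_{|\varsigma|\le2}\sum_{a'}|K_\varsigma^*K_\varsigma(a,a')|^2\,d\varsigma\lesssim m^3 .
\]
\end{lemma}

\begin{proof}
We use the following observation repeatedly. Fix the labels on one side, and sum $\prod_j|G_j|^2$ over the downward paths from a vertex on the other side. The result is at most $1$, as one sees by summing over the lowest edge first. In particular, the term $a'=a$ is at most $1$. We may discard zero rows and columns.

Let $a'$, with labels $\alpha_j'$ and increments $x_j'$, share exactly its first $i$ edges with $a$. Then $\Theta(a,b)-\Theta(a',b)$ depends only on the part $\hat b=(v_m',\dots,v_i')$ of $b$. It equals
\[
\vartheta(\hat b)=\Big(\sum_{j>i}M^{i+2-j}(x_j-x_j')\Big)\Big(\sum_{j>i}M^{j-i-1}y_j\Big)+O(m).
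\]
The gates are separated, so the first factor has modulus at least $1$. For the same reason the values of the second factor at distinct $\hat b$ are $1/M$-separated. A unit ball thus contains $\vartheta(\hat b)$ for $O(m^2)$ paths $\hat b$.

Summing over the remaining edges of $b$, we get
\[
K_\varsigma^*K_\varsigma(a',a)=\sum_{\hat b}t(\hat b)e^{i\Re(\varsigma\vartheta(\hat b))},\qquad
|t(\hat b)|\le\prod_{j>i}|G_j(\alpha_j,\beta_j)G_j(\alpha_j',\beta_j)|.
\]
Majorize the indicator of $\{|\varsigma|\le2\}$ by a nonnegative Schwartz function with compactly supported Fourier transform. The integral of the square of this sum is then $O(m^2)\sum_{\hat b}|t(\hat b)|^2$. Sum $|t(\hat b)|^2$ first over $a'$ and then over $\hat b$. The result is at most $1$. Finally sum over $i$.
\end{proof}

\subsection{Submultiplicativity}
The next lemma is a variant of the multiplicativity of norms of completely positive maps \cite{DJKR}.

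\begin{lemma}\label{submult}
For any matrices related as in \eqref{fft},
\[
\mc N(K)\le\max_{\hat a}\mc N(K^1_{\hat a})\,\max_{\hat b}\mc N(K^2_{\hat b}).
\]
\end{lemma}

\begin{proof}
Absorb $D$ in $K^1$. For a diagonal $\varphi$, restricted to the inputs extending $\hat a$, put $\varrho_{\hat a}=K^1_{\hat a}|\varphi|^2(K^1_{\hat a})^*$. Put $\Gamma_{\hat b}=(K^2_{\hat b})^*K^2_{\hat b}$. Expanding $\operatorname{tr}(K|\varphi|^2K^*)^2$ gives
\[
\|K\varphi\|_4^4\le\sum_{\hat a,\hat a',\hat b,\hat b'}
|\varrho_{\hat a}(\hat b,\hat b')|\,|\varrho_{\hat a'}(\hat b,\hat b')|\,
|\Gamma_{\hat b}(\hat a,\hat a')|\,|\Gamma_{\hat b'}(\hat a,\hat a')|.
\]
By the inequality $2xy\le x^2+y^2$ and symmetry, we may replace the last two factors by $|\Gamma_{\hat b}(\hat a,\hat a')|^2$. Put $\chi_{\hat b}(\hat a)=\varrho_{\hat a}^2(\hat b,\hat b)^{1/4}$ and apply Cauchy--Schwarz in $\hat b'$. This bounds the sum by
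\[
\sum_{\hat b,\hat a,\hat a'}|\Gamma_{\hat b}(\hat a,\hat a')|^2\chi_{\hat b}(\hat a)^2\chi_{\hat b}(\hat a')^2
=\sum_{\hat b}\|K^2_{\hat b}\chi_{\hat b}\|_4^4 .
\]
Since $\sum_{\hat b}\|\chi_{\hat b}\|_4^4=\sum_{\hat a}\|K^1_{\hat a}\varphi\|_4^4$, the lemma follows.
\end{proof}

Let $N_n$ be the maximum of $\mc N$ over circuits of length $n$. By Lemma \ref{submult}, the limit $\gamma=\lim\frac1n\log N_n$ exists and $N_n\ge e^{\gamma n}$. We assume that $\gamma>0$ and derive a contradiction.

\subsection{An extremal stationary process}
A \emph{register} is a point $R=(v,v',\mathbf G,\iota)$ of the compact space $\mc V\times\mc V'\times\mc G^\Z\times\Z_2$. Here $\Z_2$ denotes the $2$-adic integers, and $\iota$ serves as a clock. A \emph{step} replaces $v$ by a child and $v'$ by its parent, shifts $\mathbf G$, and adds $1$ to $\iota$.

Given a circuit of length $n$, extend its gates to a two-sided sequence and choose an initial clock value. An input and an output then determine a sequence of steps $R_0,\dots,R_n$, in which $G_i$ is the zeroth gate of $R_i$. The last register $R_n$ depends on the input only. A \emph{test of length $n$} is a bounded Borel function $F$ on registers such that
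\[
\mc N(Ke^{-F(R_n)})\le1
\]
for every circuit of length $n$ and all these choices.

\begin{lemma}\label{convex}
Let $F_1,\dots,F_J$ be tests of lengths $m_1\mid m_2\mid\cdots\mid m_J\mid n$. Let $t_j>0$ have sum $1$. For every circuit $K$ of length $n$,
\[
\log\mc N(K)\le\max_{a,b}\sum_jt_j\sum_{i=1}^{n/m_j}F_j(R_{im_j}).
\]
\end{lemma}

\begin{proof}
Call a pair of real functions $F(a)$, $U(b)$ \emph{admissible} for $K$ if $\mc N(e^UKe^{-F})\le1$. The norm $\mc N$ is invariant under diagonal unitaries on both sides. By the three lines theorem, admissible pairs therefore form a convex set. Increasing $F$ or decreasing $U$ preserves admissibility.

Call $A(a,b)$ a \emph{majorant} for $K$ if every pair with $F(a)-U(b)\ge A(a,b)$ for all $a,b$ is admissible. A test is a majorant. If $A$ is a majorant, then $\log\mc N(K)\le\max A$. We need two rules.

(i) In \eqref{fft}, suppose $A^1$ is a majorant for each $K^1_{\hat a}$ and $A^2$ is one for each $K^2_{\hat b}$. Then $A^1+A^2$ is a majorant for $K$. Indeed, if $F-U\ge A^1+A^2$, let $V(\hat b,\hat a)$ be the maximum of $A^2+U$ over the outputs extending $\hat b$. Then $(F,V)$ is admissible for each $K^1_{\hat a}$, and $(V,U)$ is admissible for each $K^2_{\hat b}$. Apply Lemma \ref{submult} to the weighted matrices.

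(ii) Suppose $A$ is a majorant, $(F_0,0)$ is admissible and $0<t<1$. Then $(1-t)A+tF_0$ is a majorant. Indeed, if $F-U\ge(1-t)A+tF_0$, then $(F-tF_0,U)/(1-t)$ is admissible. The pair $(F,U)$ is a convex combination of this pair and $(F_0,0)$.

Start with $F_1$ at length $m_1$. Pass to length $m_2$ by (i), mix in $F_2$ by (ii), and continue in this way up to length $n$.
\end{proof}

\begin{lemma}\label{process}
There is a stationary sequence of steps $R_i=(v_i,v_i',\mathbf G_i,\iota_i)$, $i\in\Z$, with the following properties.
\begin{enumerate}
\item[(a)] $\E\big[F(R_0)1_{\iota_0\in m\Z_2}\big]\ge\gamma$ for every test $F$ whose length $m$ is a power of two.
\item[(b)] If $p_i$ is the conditional probability of $v_i$ given $(R_j)_{j<i}$, then $\E(-\log p_i)\ge4\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take finitely many continuous tests of dyadic lengths, and weights $t_j$. Apply Lemma \ref{convex} to a circuit with $\mc N(K)\ge e^{\gamma n}$, starting the clock at $0$. Average the maximizing sequence of steps over time and let $n\to\infty$. We obtain a stationary law for which the corresponding convex combination of the expectations in (a) is at least $\gamma$. Stationary laws form a compact convex set. By the minimax theorem, a single law satisfies (a) for all continuous tests.

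Now let $F$ be a Borel test of length $m$. Choose uniformly bounded continuous functions $F_\nu$ which almost surely converge to $F$ on all inputs of the circuit with roots $v_{-m},v_0'$. Then $F_\nu+\log^+\mc N(Ke^{-F_\nu})$ is a continuous test, where $K$ is the circuit of length $m$ ending at the given register. (Define it to be $0$ on the clopen set where $v$ has fewer than $m$ ancestors.) The added term tends to $0$ boundedly. So (a) holds for $F$.

Property (a) involves only the law of one register. The tuple $(v_{i-1},v_i',\mathbf G_i,\iota_i)$ is a function of $R_{i-1}$. Let $p$ be the conditional law of $v_i$ given this tuple. Replace the process by the stationary Markov chain which chooses $v_i$ according to $p$. The law of one register does not change.

For a circuit of length one and a positive probability vector $p$ on its inputs,
\[
\|Kp^{1/4}\varphi\|_4\le\|Kp^{1/4}\varphi\|_2\le\Big(\sum p^{1/2}|\varphi|^2\Big)^{1/2}\le\|\varphi\|_4 .
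\]
So $-\frac14\log p$ is a test, once $p$ is mixed with a small multiple of the uniform law. Apply (a) and let this multiple tend to zero. This gives (b).
\end{proof}

Let $(\omega_i,\sigma_i)$ be the state of $v_i$, and let $a_i$ be the word of the edge $v_{i-1}v_i$. Then $\omega_i=\cdots a_{i-1}a_i$. Let $\mc E$ be the $\sigma$-algebra generated by all $v_i',\mathbf G_i,\iota_i$. It is shift invariant, and it is contained in the $\sigma$-algebra of $(R_j)_{j<i}$ for every $i$. Let $\mc E_0$ be generated by $\mc E$, $a_{\le0}$ and $\sigma_0$. Put $\mathfrak h=H(a_1\mid\mc E_0)$.

\begin{lemma}\label{entropy}
We have $H(a_1,\dots,a_n\mid\mc E_0)=n\mathfrak h$ and $H(a_1,\dots,a_n\mid\mc E)=n\mathfrak h+o(n)$.
\end{lemma}

\begin{proof}
By \eqref{path}, the ratio $\sigma_i/\sigma_0$ is a function of $a_{\le i}$, and its modulus is $\sim1$. The first statement is thus the chain rule. The second entropy is $n\mathfrak h'+o(n)$, where $\mathfrak h'=H(a_1\mid a_{\le0},\mc E)\ge\mathfrak h$.

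Given $\e>0$, approximate the conditional law of $a_1$ given $\mc E_0$ by a law $\tilde p$ which is bounded below, is uniformly continuous in $\sigma_0$, and satisfies $\E(-\log\tilde p(a_1))\le\mathfrak h+\e$. Reveal $\sigma_0$ to a small fixed accuracy. Together with $a_{\le i}$, this gives $\sigma_i$ to a comparable accuracy for every $i\ge0$. Using $\tilde p$ to predict each $a_{i+1}$, we get $n\mathfrak h'\le O_\e(1)+n(\mathfrak h+2\e)$. Hence $\mathfrak h'=\mathfrak h$.
\end{proof}

\subsection{Concluding the proof of Proposition \ref{four}}
We construct a test which violates Lemma \ref{process}(a). Let $m$ be a large power of two.

\subsubsection{The test}
Fix a net in $\mathbb A$ of mesh $e^{-\gamma m/4}$, with $O(e^{\gamma m/2})$ points. Consider a circuit $K$ of length $m$ whose input root has state $(\omega,\sigma)$. Let $\tilde\omega$ consist of the last $C_2m$ letters of $\omega$, and let $\tilde\sigma$ be a net point nearest to $\sigma$. For each possible pair $(\tilde\omega,\tilde\sigma)$ fix one tree with this root state. Let $\tilde K$ be the circuit with this input tree, and with the gates and the output root of $K$. Put
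\[
\tilde W(a,\varsigma)=\sum_{a'}|\tilde K_\varsigma^*\tilde K_\varsigma(a,a')|^2 .
\]
Call an input of $K$ \emph{regular} if its sequence of labels is also that of an input of $\tilde K$. Let $\mc S$ be the set of regular inputs with $\tilde W(a,\sigma/\tilde\sigma)\le e^{\gamma m}$.

The increments of a regular input are $\sigma/\tilde\sigma$ times those in $\tilde K$, up to $O(\theta^{C_2m})$. So the regular columns of $K$ agree with those of $\tilde K_{\sigma/\tilde\sigma}$ up to a total error $e^{O(m)}\theta^{C_2m}$. Fix $C_2$ so that this tends to zero. Schur's test then gives $\mc N(K1_{\mc S})\le2e^{\gamma m/4}$. By the triangle inequality,
\[
F=\gamma m/4+\log4\ \text{ on }\mc S,\qquad F=\log(2N_m)\ \text{ off }\mc S
\]
is a test of length $m$.

\subsubsection{The exceptional scales}
Fix the gates, the output root, $\tilde\omega$, and the $m$ words of an input. We claim that these data determine a set $B\subset\mathbb A$ such that the input lies in $\mc S$ unless $\sigma\in B$, and
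\begin{equation}\label{bad}
\text{the $e^{-C_3m}$-neighborhood of $B$ has measure }O(me^{-\gamma m/4})
\end{equation}
for some constant $C_3$.

Suppose first that the input is not regular. Follow its words in both trees until the types first differ. At that vertex the two scales lie in different cells and differ by $O(e^{-\gamma m/4})$. By \eqref{path}, $\sigma$ is then within $O(e^{-\gamma m/4})$ of one of $O(m)$ hyperplanes determined by the data.

Suppose next that the input is regular but not in $\mc S$. For each $\tilde\sigma$, Lemma \ref{mean} shows that the set of $\varsigma$ with $|\varsigma|\le2$ and $\tilde W(a,\varsigma)>e^{\gamma m}/2$ has measure $O(m^3e^{-\gamma m})$. The function $\tilde W(a,\cdot)$ has Lipschitz constant $e^{O(m)}$. Summing over the $O(e^{\gamma m/2})$ values of $\tilde\sigma$ proves the claim.

\subsubsection{The process often avoids the exceptional scales}
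Put $\kappa=\gamma/\log M$, and take $n_0$ from Proposition \ref{equi} for $\kappa/2$. Let $l=m/L$ and $\rho=M^{-l}$, where $L$ is a fixed power of two so large that $e^{-\gamma m/5}\le\rho^{n_0}$. Fix $n_1$ with $\rho^{n_1}\le e^{-2C_3m}$, and take $N$ from the proposition. None of $L,n_1,N$ depends on $m$.

Divide the sequence $a_1,a_2,\dots$ into consecutive segments: $A_1,\dots,A_N$ of $l$ steps each, followed by $A_{N+1}$ of $(C_2+2)m$ steps. Let $t$ be the first time $\ge Nl+C_2m$ with $\iota_t\in m\Z_2$. Consider the circuit with roots $v_t,v'_{t+m}$, and its input $a=(v_t,\dots,v_{t+m})$. The set $B$ belonging to it is determined by $\mc E$ and $A_{N+1}$.

Let $z_j$, for $j\le N$, be the concatenation of the words in $A_j$. Call a value of $z_j$ \emph{heavy} if its conditional probability given $\mc E$ exceeds $\rho^\kappa=e^{-\gamma l}$. Let $\Omega$ be the event that no $z_j$ is heavy and
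\begin{equation}\label{sigmat}
\sigma_t=M^t\sigma_0\,r_{z_1\cdots z_Ny}(\omega_0)\in B,\qquad y=a_{Nl+1}\cdots a_t .
\end{equation}
We claim that $\PP(\Omega)\to0$ as $m\to\infty$.

Define a second law $\mathbb Q$. It agrees with $\PP$ on $\mc E_0$. Given $\mc E_0$, it makes $A_1,\dots,A_{N+1}$ independent, each with its conditional law given $\mc E$. Under $\mathbb Q$ we define $\sigma_t$ by the formula in \eqref{sigmat}. By Lemma \ref{entropy} and stationarity, the relative entropy is
\[
D(\PP\|\mathbb Q)=\sum_jH(A_j\mid\mc E)-H(A_1,\dots,A_{N+1}\mid\mc E_0)=o(m).
\]

To bound $\mathbb Q(\Omega)$, condition on $\mc E_0$ and $A_{N+1}$. If some $z_j$ is non-heavy with probability less than $\rho^{\kappa/2}$, then $\Omega$ has at most this probability. Otherwise condition also on all $z_j$ being non-heavy. They are then independent, with atoms at most $\rho^{\kappa/2}$. By \eqref{path}, the words $z_j$ (for the first kind) or $\bar z_j$ (for the second kind) have size $\sim\rho$.

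Up to an additive constant, a logarithm of $\sigma_t$, or of $|\sigma_t|$ if $\K=\R$, is
\[
\ell_{wz_1\cdots z_N}(g_yo)\quad\text{(first kind)},\qquad
\ell_{\bar y\bar z_N\cdots\bar z_1}(x_{\omega_0})\quad\text{(second kind)}.
\]
In the first case $w$ is a long suffix of $\omega_0$, and there is an error which we can make as small as we like. The imaginary part ranges over an interval of length $O(m)$. Taking logarithms therefore multiplies the measure in \eqref{bad} by $O(m)$. So Proposition \ref{equi} applies, and $\mathbb Q(\Omega)\le\max(\rho,\rho^{\kappa/2})$. This is exponentially small in $m$. Hence
\[
\PP(\Omega)\le\frac{D(\PP\|\mathbb Q)+\log2}{\log(1/\mathbb Q(\Omega))}=o(1).
\]

Next we show that heavy values are avoided with probability bounded below. By Lemma \ref{process}(b) and the ergodic theorem, the limit of $-\frac1n\sum_{i=1}^n\log p_i$ exceeds $3\gamma$ with some probability $\beta>0$. So with probability at least $\beta-o(1)$, the product of the $p_i$ over each of $A_1,\dots,A_N$ is at most $e^{-2\gamma l}$. Given the registers before $A_j$, there are at most $e^{\gamma l}$ heavy values of $z_j$, and each corresponds to at most one path. The probability that $z_j$ is heavy while this product is at most $e^{-2\gamma l}$ is therefore at most $e^{-\gamma l}$. We conclude that
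\[
\PP(a\in\mc S)\ge\beta-o(1).
\]

Finally, $\log N_m=\gamma m+o(m)$. Stationarity and Lemma \ref{process}(a) give
\[
\gamma m\le m\,\E\big[F(R_0)1_{\iota_0\in m\Z_2}\big]=\E F(R_{t+m})\le(1-3\beta/4)\gamma m+o(m).
\]
This contradiction proves Proposition \ref{four}.\qed

\section{Proof of Theorem \ref{fup}}\label{secfup}

We prove by induction on $p=2,4,8,\dots$ that, under the hypotheses of the theorem,
\begin{equation}\label{induct}
\|\mc F_\lambda(A,B)\|_{[p]}\lesssim_{p,\e}|\lambda|^{\delta/2+\e}\quad\text{for every }\e>0 .
\end{equation}
We have $|A|,|B|\lesssim|\lambda|^{\delta+\e}$. This gives the case $p=2$. It also shows that \eqref{induct} for large $p$ implies the theorem, since $\|K\|\le|A|^{1/p}\|K\|_{[p]}$.

Assume \eqref{induct} for $p$. Fix $\e$, take $M$ large, and build trees for the kinds of the two model sets. Constants in exponents $O(\e)$ are absolute.

\subsection{Decomposing one gate}
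Consider the gate $G^0(\alpha,\beta)=e^{i\Re(M\hat x\hat y)}$, where $\hat x,\hat y$ are the rounded increments of $\alpha,\beta$. For a fixed type, the rounded increments lie within $O(1/M)$ of $\hat\sigma X_{\hat\omega}$. By Lemma \ref{count}, a ball of radius $O(1/M)$ contains $O(M^\e)$ of them. Lemma \ref{stable}(b) and \eqref{induct} show that each matrix of $G^0$ has $[p]$-norm at most $M^{\delta/2+O(\e)}$.

By the same count, we can divide each $\mc C(\tau)$ into $O(M^\e)$ classes whose rounded increments are $(4C_1+3)/M$-separated. Apply Lemma \ref{split} to each pair of classes. Index the pieces by the two class numbers, the value of $u$ and a serial number, adding zero matrices where necessary. We obtain $G^0=\sum_\nu G^\nu$, with $M^{O(\e)}$ separated gates satisfying
\begin{equation}\label{pieces}
\|G^\nu\|\le u_\nu M^{\delta/2+O(\e)},\qquad\|G^\nu\|_{[2]}\le u_\nu^{1-p/2}M^{\delta/2+O(\e)} .
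\end{equation}

\subsection{Doubling the exponent}
Let $K^0$ be a circuit of length $n$ all of whose gates are $G^0$. It is the sum of the $M^{O(\e)n}$ circuits $K$ with gates $G^{\nu_1},\dots,G^{\nu_n}$. Put $u=\prod_iu_{\nu_i}$. Apply \eqref{opnorm}, and apply Proposition \ref{four} to the normalized gates. For large $n$, \eqref{pieces} gives
\[
\|K\|\le uM^{(\delta/2+O(\e))n},\qquad\|K\|_{[4]}\le u^{1-p/2}M^{(\delta/2+O(\e))n}.
\]
We have $\|K\|_{[2p]}^{2p}\le\|K\|^{2p-4}\|K\|_{[4]}^4$, and the powers of $u$ cancel. Summing over the circuits,
\begin{equation}\label{K0}
\|K^0\|_{[2p]}\le M^{(\delta/2+O(\e))n}.
\end{equation}

\subsection{Returning to the Fourier matrix}
The \emph{positions} of an input and an output are $x=\sum M^{1-i}x_i$ and $y=\sum M^{j-n}y_j$. We have
\[
M^nxy=\Theta+\sum_iM\hat x_i\hat y_i
+\sum_i\Big(M(x_i-\hat x_i)\cdot y_i+\hat x_i\cdot M(y_i-\hat y_i)+x_i\cdot\sum_{j<i}M^{1+j-i}y_j\Big).
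\]
The first two terms give the phase of $K^0$. The rest consists of $3n$ products of a function of the input and a function of the output, all bounded independently of $M$. By Lemma \ref{stable}(a) they cost a factor $C^n\le M^{\e n}$. So \eqref{K0} also holds for the matrix $(e^{i\Re(M^nxy)})$.

Now let $A\subset X_\omega$ and $B\subset X'_{\omega'}$ be as in the theorem, and let $M^n\le|\lambda|<M^{n+1}$. We may assume that $n$ is large. Split $A$ among the $O_M(1)$ sets $q_v(\omega)+r_v(\omega)X_{\omega v}$, where $v$ runs over the prefix-minimal words with $|\lambda r_v(\omega)|\le C_0M^n$. Then $\sigma=M^{-n}\lambda r_v(\omega)$ lies in $\mathbb A$. Up to a diagonal unitary, each part of the matrix is $\mc F_{M^n}(A',B)$, with $A'\subset\sigma X_{\omega v}$ an $M^{-n}$-separated set.

Take roots with states $(\omega v,\sigma)$ and $(\omega',1)$. By \eqref{path}, every point of $A'$ or $B$ is within $O(M^{-n})$ of the position of an input or an output, respectively. This assignment is $O_M(1)$-to-one. Lemma \ref{stable}(b) now gives \eqref{induct} for $2p$.\qed

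\section{Proof of Theorem \ref{main}}\label{secmain}

By \eqref{trace} we may assume that $\delta/2+\e<\Re s\le\delta$. Put $\tau=\Im s-ik\in\K$ and $h=1/|\tau|$. Suppose $\mc L_{s,k}u_0=u_0$ with $u_0\in\mc H$. With $\pi$ as in Proposition \ref{quad}, put $u=W_{s,k}(\pi')\,u_0\circ\pi$. We extend all real analytic functions on $\K$, including real parts, holomorphically to a neighborhood in $\C^d$. We write $D(x,r)$ for polydiscs there.

Let $\mc W$ be the set of words with $\|w\|\le h^{1/2}$ no proper suffix of which has this property. Define $\mc W'$ in the same way with prefixes. Substituting the eigenvalue equation into itself gives the refined equation of \cite{DZw,Fu}:
\begin{equation}\label{refined}
u=\sum_{w\in\mc W}e^{\Re s\,\Re\ell_w+i\Re(\tau\ell_w)}\,u\circ g_w\quad\text{near }\Lambda .
\end{equation}

Let $\Lambda_h$ be a maximal $h$-separated subset of $\Lambda$. Partition it into sets $\Lambda_v\subset g_v(\Lambda)$, for $v\in\mc W'$. Put $x_v=g_v(o)$, and choose $x_{w,v}\in\Lambda_h$ within $h$ of $g_{wv}(o)$. Choose a constant $C$, and then a constant $C'$, such that
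\[
g_v(\Lambda)\subset D(x_v,Ch^{1/2}/4),\qquad g_w(D(x_v,Ch^{1/2}))\subset D(x_{w,v},C'h).
\]
Put $U(x)=\sup_{D(x,C'h)}|u|$ for $x\in\Lambda_h$.

On $D(x_v,Ch^{1/2})$, write the term $w$ of \eqref{refined} as $e^{i\Re(\tau\xi_w(x_v)(z-x_v))}F_{w,v}(z)$. The quadratic remainder of the phase is $O(|\tau|h)=O(1)$. Hence
\[
|F_{w,v}|\lesssim h^{\Re s/2}U(x_{w,v})\quad\text{on }D(x_v,Ch^{1/2}).
\]
For $x\in\Lambda_v$ and $z\in D(x,C'h)$, expand
\[
F_{w,v}(z)=\sum_\alpha F_{w,v,\alpha}\Big(\frac{z-x_v}{Ch^{1/2}}\Big)^\alpha,\qquad
e^{i\Re(\tau\xi_w(x_v)(z-x))}=\sum_\beta E_{w,v,\beta}\Big(\frac{z-x}h\Big)^\beta .
\]
The coefficients do not depend on $x$. By Cauchy's estimates, $F_{w,v,\alpha}$ obeys the same bound as $F_{w,v}$, and $|E_{w,v,\beta}|\le O(1)^{|\beta|}/\beta!$. For small $h$ we get
\begin{equation}\label{U}
U(x)\le\sum_{\alpha,\beta}2^{-|\alpha|}(C')^{|\beta|}
\Big|\sum_{w\in\mc W}e^{i\Re(\tau\xi_w(x_v)(x-x_v))}F_{w,v,\alpha}E_{w,v,\beta}\Big|.
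\end{equation}

The matrix in \eqref{U} is a Fourier matrix with $\lambda=\tau g_v'(o)$, so $|\lambda|\sim h^{-1/2}$. The points $(x-x_v)/g_v'(o)$ lie in the model set $\psi_v(\Lambda)$ and are $\gtrsim h^{1/2}$ apart. The points $\xi_w(x_v)$ lie within $O(h^{1/2})$ of a model set of the second kind. By Lemma \ref{count}, a ball of radius $O(h^{1/2})$ contains $O(h^{-\e'})$ of them, for every $\e'>0$. Theorem \ref{fup} and Lemma \ref{stable}(b) bound the norm of the matrix by $O(h^{-\delta/4-\e/8})$. Minkowski's inequality gives
\[
\sum_{x\in\Lambda_v}U(x)^2\lesssim h^{\Re s-\delta/2-\e/4}\sum_{w\in\mc W}U(x_{w,v})^2 .
\]

The words $wv$ have size $\sim h$, and each arises from $O(1)$ pairs $(w,v)$. By Lemma \ref{count}, each point of $\Lambda_h$ occurs as $x_{w,v}$ at most $O(h^{-\e/4})$ times. Summing over $v$,
\[
\sum_{x\in\Lambda_h}U(x)^2\lesssim h^{\e/2}\sum_{x\in\Lambda_h}U(x)^2 .
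\]
For small $h$ this forces $U=0$. So $u_0$ vanishes near $\mc J$, and the eigenvalue equation gives $u_0=0$.\qed

\medbreak
Corollary \ref{zeros} follows, because each $Z(\cdot,k)$ is entire and has no zeros in $\Re s>\delta$.

\begin{proof}[Proof of Corollary \ref{orbits}]
The $j$th singular value of $\mc L_{s,k}$ is at most $e^{C(1+|s|+|k|)-j^{1/d}/C}$. Hence $\log|Z(s,k)|\le C(1+|s|+|k|)^{d+1}$. By Theorem \ref{main} and the Borel--Carath\'eodory inequality, $Z'/Z$ grows at most polynomially in $|\Im s|+|k|$ on $\Re s\ge\delta/2+\e/2$, away from its finitely many poles. By \eqref{trace} and $\delta-1\leq\delta/2$, the series $\sum_O\log|\lambda_O|\,W_{s,k}(\lambda_O)^{-1}$ differs from $Z'/Z$ by a function which is holomorphic and bounded on this half plane, uniformly in $k$.

Insert the Mellin representation of $\varphi$. The function $\hat\varphi$ decays rapidly in $|\Im s|+|k|$. We may therefore move the contour to a vertical line without zeros between $\Re s=\delta/2+\e/2$ and $\Re s=\delta/2+\e$. The residues give the stated sum, up to $O(T^{\delta/2+\e})$.
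\end{proof}

\end{document}
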